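\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The lifetime of travelling waves]
{The lifetime of travelling waves in the stochastic Nagumo equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lifetime of the travelling wave is determined for the Nagumo equation on the whole line with
weak space-time white noise, including its prefactor and its limit law. The wave keeps its speed,
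and at most times its shape, until it meets a droplet created by the noise. These droplets form a
Poisson process whose intensity is given by Langer's formula, and the rescaled solution converges
to the Kolmogorov--Johnson--Mehl--Avrami model of nucleation and growth.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
This paper determines how long a travelling wave in a noisy bistable medium survives, and what
destroys it. The question comes from the propagation of signals along nerve axons, where noise
perturbs the signal and also excites the axon spontaneously (cf. \cite{SaS}). We study the Nagumo
equation on the real line with additive space-time white noise of strength $\sqrt{2\eps}$. We show
that the wave travels with its deterministic speed $c$ up to the time $\zeta T$, where
$$
T=\mathrm{const}\cdot\eps^{1/4}e^{E_*/(2\eps)},\qquad P(\zeta>t)=e^{-ct^2}.
$$
Here $E_*$ is the energy of the critical nucleus, and the constant is explicit. The exponent is
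half of the Arrhenius exponent, and the limit law is not exponential.

\smallskip\noindent
Stannat \cite{St} proved stability of the Nagumo wave under trace-class noise by means of an
adapted phase. Phase reductions were developed further in \cite{IM,KS,EFHP}, and stability on
exponentially long time intervals was obtained in \cite{HH,Ma}. These results bound the lifetime
from below. On the line they require noise that is localized or vanishes at the rest states.
Without such an assumption the state ahead of the wave is only metastable, and one has to
understand its decay in infinite volume.

\smallskip\noindent
Physics has a classical prediction for this decay. Supercritical droplets appear at a rate given
by Langer's formula \cite{La,BL}, and then grow and merge as in the model of Kolmogorov, Johnson,
Mehl and Avrami \cite{Ko,JM,Av}. For one-dimensional stochastic reaction-diffusion equations this
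picture was derived formally by Vanden-Eijnden and Westdickenberg \cite{VW}, from whom we take the
idea of cutting the system into almost independent pieces. Rigorous transition times are known on
a fixed bounded interval, on the exponential scale \cite{FJ} and with the prefactor \cite{BG,Ba}.
For kinetic Ising models the relaxation time in infinite volume is known on the exponential scale
\cite{DS,SS}, and \cite{BHS} gives sharp asymptotics for the first droplet in a large box. We prove
the whole prediction, prefactor and scaling limit together. We know of no earlier proof of it for a
stochastic partial differential equation.

\smallskip\noindent
Section \ref{sec1} treats the deterministic equation. Its main result, Proposition \ref{faster},
says that a front which does not look like the travelling wave is strictly faster. In Section
\ref{sec2} we add the noise. Theorem \ref{rate} states Langer's formula on a growing circle, and
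from it we deduce our main result, Theorem \ref{main}. Theorem \ref{rate} is proved in Section
\ref{sec3}.

\smallskip\noindent
We compute the rate as a flux through the saddle, in the spirit of \cite{Ch,BEGK}, and treat the
translation mode as in \cite{La,Co}. Two further devices are used. The reaction coordinate is the
maximum of the profile after one unit of deterministic time, which is globally defined and
nondegenerate at the nucleus. Long stays near the nucleus, which large deviation estimates cannot
exclude, are ruled out by adding $\eps^2$ to the drift. This turns such a stay into a nucleation
but changes probabilities only by a factor $1+o(1)$.

\section{The deterministic case}\label{sec1}

\noindent
Let $0<a<\frac12$ and consider
\begin{equation}\label{Nag}
\partial_tv=\partial_x^2v+f(v),\qquad f(v)=v(1-v)(v-a).
\end{equation}
Every Nagumo equation with nonzero wave speed reduces to this one by scaling and symmetry. With
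$k=1/\sqrt2$ it has the solution $v^{TW}(x-ct)$, where
$$
v^{TW}(x)=(1+e^{kx})^{-1},\qquad c=k(1-2a).
$$
Throughout, $C$ and $\kappa$ denote large and small positive constants. They may change from line
to line and never depend on $\eps$. Put
$$
V(s)=-\int_0^sf,\qquad \cE(w)=\int\tfrac12w'^2+V(w)\,dx,\qquad F(w)=w''+f(w).
$$
The bounded solutions of $F(w)=0$ are the constants $0,a,1$, a family of periodic solutions, and
the translates of the \emph{critical nucleus}
$$
q(x)=\frac{3a}{1+a+\alpha\cosh(\sqrt a\,x)},\qquad \alpha=\sqrt{\tfrac12(1-2a)(2-a)} .
$$
We call those different from $0$ and $1$ \emph{intermediate}. Their orbits in the phase plane are
nested around $(a,0)$. They take values in $(0,b]$, where $b=q(0)\in(a,1)$, and only the translates
of $q$ attain $b$. We have $V(b)=0$, $V>0$ on $(-\infty,b)\setminus\{0\}$, and
$$
E_*:=\cE(q)=\int q'^2\,dx=2\int_0^b\sqrt{2V(s)}\,ds .
$$
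The operator $H=-\partial_x^2-f'(q)$ has essential spectrum $[a,\infty)$. Its zero mode $q'$ changes
sign once, so $H$ has exactly one negative eigenvalue $-\lambda$. Since $f'\le\frac13$, we have
$\lambda\le\frac13$.

\begin{lemma}\label{unstable}
Let $w$ be intermediate. There are $\kappa>0$, a bounded open interval $I$ and a continuous
function $\psi\le1$, positive in $I$ and zero outside, with $\psi''+f'(w)\psi=2\kappa\psi$ in $I$.
For small $s>0$ the solution of \eqref{Nag} starting from $w+s\psi$ tends to $1$ locally uniformly.
\end{lemma}

\begin{proof}
The lowest Dirichlet eigenvalue of $-\partial_x^2-f'(w)$ on a long interval is negative. For $w=a$
this follows from $f'(a)>0$, for $w=q$ from $\lambda>0$, and for periodic $w$ from Sturm's theorem
applied to $w'$. Let $\psi$ be the eigenfunction. Then $w+s\psi$ is a subsolution for small $s$, so
the solution increases to a bounded stationary solution $\hat w\ge w$, $\hat w\ne w$. If $\hat w$
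were intermediate, nestedness would put it on the same orbit as $w$. The two would then touch at a
maximum of $w$ and coincide. Hence $\hat w=1$.
\end{proof}

\noindent
Let $b_0=(a+b)/2$. The next lemma collects two classical facts on spreading.

\begin{lemma}\label{spread}
Let $M\ge1$.
\begin{enumerate}[(a)]
\item There is $R_0$ such that $\sup_{|x|\le c't}|v(t,x)-1|\to0$ as $t\to\infty$ for every $c'<c$,
uniformly over all solutions with $|v(0)|\le M$ and $v(0)\ge b_0$ on $[-R_0,R_0]$.
\item For $c_1>c$ the equation $\Psi''+c_1\Psi'+f(\Psi)=0$ has a positive solution on $[0,\infty)$
with $\Psi(0)=M$ and $\Psi'\le-\kappa\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For data in $[0,1]$ and any bistable nonlinearity with positive wave speed, this follows from
\cite[Theorem 3.2]{FM} and comparison. In general $-\delta\le v\le1+\delta$ after a bounded time,
and $v\ge b_0$ still holds on a long interval if $R_0$ is large. Apply the same theorem to
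$f-C\delta$. It produces arbitrarily long intervals on which $v\ge b_0$, so $\delta$ can afterwards
be decreased. The wave speed of $f-C\delta$ tends to $c$ as $\delta\to0$.

(b) On the stable manifold of $0$ write $\Psi'=-P(\Psi)$, so that $P'=c_1-f/P$. The function
$P_0(s)=ks(1-s)$ solves this equation with $c$ in place of $c_1$. We have $P'(0)>k$, and $P$ cannot
cross $P_0$ from above. Moreover $(P-P_0)'\ge c_1-c$ on $(a,1)$, and $P'>0$ beyond $1$. Hence
$P(s)\ge\kappa s$ on $[0,M]$.
\end{proof}

\subsection{Main result in the deterministic case}

\begin{definition}
A function $w$ \emph{shows a $\delta$-wave at $X$} if $|w(X+y)-v^{TW}(y)|\le\delta$ for all
$|y|\le1/\delta$.
\end{definition}

\begin{proposition}\label{faster}
For every $\delta>0$ there are $\beta>0$ and $C$ with the following property. Let
$v:\R\times\R\to[0,1]$ solve \eqref{Nag}, with $v(0)\ge b_0$ on $[-R_0,R_0]$. Let $n\ge C$, and let
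$m$ be the measure of the set of $t\in[0,n]$ at which $v(t)$ shows no $\delta$-wave in $[0,Cn]$. Then
$$
v(n,x)\ge1-\delta\qquad\text{for }0\le x\le cn+\beta m-C .
$$
\end{proposition}

\begin{proof}
Let $p=1-v$ and $\rho=2ak<k$. Direct differentiation gives
\begin{equation}\label{identity}
\partial_tp^3=\partial_x^2p^3-k\,\partial_x(4p^3-3p^4)+3avp^3-6p\,(\partial_xp-kvp)^2 .
\end{equation}
The last bracket is the shape defect function of \cite{AHR}. By Lemma \ref{spread}(a),
$\partial_tp\le\partial_x^2p-(1-a-o(1))p$ on $|x|\le\frac23ct$ as $t\to\infty$. Since $k^2+kc=1-a$,
the function $C\cosh(\frac34kx)e^{-kct/2}$ is an upper barrier there. Thus
$p+|\partial_xp|\le Ce^{-kct/2}$ at $x=0$. Put
$$
Z=\int_0^\infty e^{-\rho(x-ct)}p^3\,dx,\qquad
I=6\int_0^\infty e^{-\rho(x-ct)}p\,(\partial_xp-kvp)^2\,dx .
$$
We integrate \eqref{identity} by parts and use $\rho^2-k\rho(4-3p)+3av=-\rho c$. This yields
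$$
\dot Z=-I+O(e^{-kct/2}).
$$

We claim that $v(t)$ shows a $\delta$-wave in $[0,Ct]$ if $t$ is large, $Z\ge e^{-kct/4}$ and $I/Z$
is small. Consider a sequence of solutions and times with $t\to\infty$, $Z\ge e^{-kct/4}$ and
$I/Z\to0$. Define $\Xi\le Ct$ by $Z=e^{\rho(ct-\Xi)}$. Then $\nu=e^{-\rho(x-\Xi)}p^3dx$ is a
probability measure on $\R_+$, and $\partial_xp/p-kv\to0$ in $L^2(\nu)$. Integration by parts gives
$\int\partial_xp/p\,d\nu\to\rho/3$, hence $\int v\,d\nu\to2a/3<\frac13$. So
$\nu(v\le\frac12)\ge\frac13$ eventually. The first point $X\ge0$ with $v(t,X)=\frac12$ therefore
satisfies $X\le\Xi+C$, and $X\to\infty$. Near $X$ the weight $e^{-\rho(x-\Xi)}$ is bounded below.
Every $C^1_{loc}$-limit of $v(t,X+\cdot)$ thus solves $w'=-kw(1-w)$, $w(0)=\frac12$, and equals
$v^{TW}$. This proves the claim.

Let $\hat Z=\max(Z,e^{-kct/4})$. Then $(\log\hat Z)'\le Ce^{-kct/4}$ for almost all $t$. At large
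times that are counted in $m$, the claim improves this bound by a constant $\beta\rho>0$. Hence
$Z(n)\le Ce^{-\beta\rho m}$, that is,
$$
\int_0^\infty e^{-\rho(x-cn-\beta m)}p(n,x)^3\,dx\le C .
$$
Since $\partial_xp$ is bounded, the assertion follows.
\end{proof}

\section{Stochastic stability}\label{sec2}

\noindent
Let $\dot W$ be space-time white noise and consider
\begin{equation}\label{SNag}
\partial_tv=\partial_x^2v+f(v)+\sqrt{2\eps}\,\dot W .
\end{equation}
A solution in a space-time rectangle is a continuous function satisfying \eqref{SNag} there in the
sense of distributions. For bounded continuous data there is a unique solution on $\R_+\times\R$
(see \cite{Iw}). The same holds on the cylinder obtained by gluing the sides of a rectangle, and a
solution on the cylinder is also a solution in the rectangle. All limits refer to $\eps\to0$, and
``w.h.p.'' means with probability tending to one. Define
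\begin{equation}\label{J}
J=\frac{3\lambda a^{7/4}}{\pi^{3/2}\alpha}\,\eps^{-1/2}e^{-E_*/\eps},\qquad T=J^{-1/2},
\end{equation}
and the auxiliary scales
$$
\Lambda=\log(1/\eps),\qquad \tau=\Lambda^7,\qquad \varrho=\exp(-a\Lambda^6/4).
$$

The difference $d=u-v$ of two solutions satisfies $\partial_td=\partial_x^2d+f(u)-f(v)$. Where $d>0$,
\begin{equation}\label{diff}
f(u)-f(v)\le\tfrac13d-\tfrac14d^3,\qquad\text{and}\qquad
f(u)-f(v)\le-\tfrac a2d\quad\text{if }u\le\tfrac a6 .
\end{equation}
The following estimates therefore hold for every realization of the noise.

\begin{lemma}\label{compare}
Let $u,v$ be solutions in a rectangle. The drift of $u$ may also be $f-\eps^2$.
\begin{enumerate}[(a)]
\item There is a universal $M_0\ge1$ such that $u-v\le M_0$ at distance at least $1$ from the bottom
and the sides. If $u-v\le1$ initially, no distance from the bottom is needed.
\item Let the rectangle be $[t-\Lambda^6,t]\times[x-\tau,x+\tau]$, and let $u\le a/6$ outside a set
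of times of measure at most $\Lambda^5$. Then $u(t,x)\le v(t,x)+\varrho$ for small $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[t_0,t_1]\times[x_1,x_2]$ use the barrier $C(1+(s-t_0)^{-1/2}+(y-x_1)^{-1}+(x_2-y)^{-1})$,
without the second term in the second case of (a). For (b) let $m(s)$ be the measure of the
exceptional times before $s$. By (a) and \eqref{diff},
$$
Ce^{2m(s)}\Big(e^{-a(s-t+\Lambda^6)/2}+e^{-\tau\sqrt{a/2}}\cosh\big((y-x)\sqrt{a/2}\big)\Big)
$$
is a barrier on the rectangle shrunk by $1$.
\end{proof}

\begin{definition}
The noise is \emph{tame} on a rectangle or cylinder $Q$ if
$\sqrt{2\eps}\,\dot W=(\partial_t-\partial_x^2)z+h$ in $Q$, where $z$ is continuous and vanishes
initially, $\|z\|_\infty\le\eps^{1/4}$, and $\|h\|^2_{L^2(Q)}\le8E_*$.
\end{definition}

\noindent
Let the sides of $Q$ be at most $\Lambda^9$. The stochastic heat convolution on $Q$ is then
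$O(\sqrt\eps\Lambda^C)$ w.h.p., so w.h.p. the noise is tame with $h=0$. Borell's inequality
\cite{Bo} states that a set of Gaussian measure at least $\frac12$, enlarged by the Cameron--Martin
ball of radius $r$, has measure at least $1-e^{-r^2/2}$. Hence
\begin{equation}\label{tame}
P(\text{the noise is not tame on }Q)\le e^{-2E_*/\eps}=o(J).
\end{equation}

The solution of $(\partial_t-\partial_x^2+1)z_h=h$ with zero data is bounded in a H\"older norm by
$C\|h\|_2$. Applying the barrier of Lemma \ref{compare}(a) to $\pm(v-z-z_h)$, we find that under
tame noise $|v|\le M$ at distance $1$ from the bottom and the sides, and that $v-z$ is locally
equicontinuous. We fix $M$ so large that the bound extends to the bottom for data bounded by the
constant $M_1$ of Theorem \ref{rate}(a). In particular, along any sequence with $\eps\to0$ and
$h\to0$ in $L^2_{loc}$, a subsequence of solutions converges locally uniformly to a solution of
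\eqref{Nag}. We refer to this as \emph{compactness}.

\begin{lemma}\label{growth}
Let $R$ be large enough. For every $\delta>0$ there are $n,\kappa$ such that the following holds
for small $\eps$. Let the noise be tame on $Q$, let $|v|\le M$ be a solution in $Q$, and let
$v(t_0)\ge b_0$ on $[x_0-R,x_0+R]$. Let $x_0$ and $x$ have distance at least $n$ from the sides, and
$$
|x-x_0|\le(c-\delta)(t-t_0)-n .
$$
If the norm of $h$ over the times $[t-n,t]$ is at most $\kappa$, then $|v(t,x)-1|\le\delta$. This
last condition fails only for a set of times $t$ of bounded measure.
\end{lemma}

\begin{proof}
Call $(t,x)$ lit if $v(t)\ge b_0$ on $[x-R_0,x+R_0]$. Fix $c'<c$ and assume $\delta<1-b$. By Lemma
\ref{spread}(a) and compactness, for every large $n_1$ there are $n_2,\kappa_1$ such that:
\begin{itemize}
\item[$(*)$] if $(t,x)$ is lit and $h$ has norm at most $\kappa_1$ on
$[t,t+2n_1]\times[x-n_2,x+n_2]$, then $|v(t+s,y)-1|\le\delta$ for $n_1\le s\le2n_1$ and
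$|y-x|\le c's+R_0$.
\end{itemize}
So a line of speed at most $c'$ starting from a lit point is lit from time $n_1$ on, provided $h$
has norm at most $\kappa_1$ in a tube of bounded width around it. Among more than $8E_*/\kappa_1^2$
disjoint parallel tubes one has this property. Hence there is $R(c')$ such that, if $v(t_0)\ge b_0$
within $R(c')$ of $x_0$, then at every time after $t_0+n_1$ there is a lit point within $R(c')$ of
any given line of speed at most $c'$ through $(t_0,x_0)$.

Take $R\ge R(c/2)$ and $c'=c-\delta$. After a bounded delay there is always a lit point within $R$
of $x_0$. Within a bounded time we find a time interval of any prescribed length on which $h$ has
any prescribed small norm. By $(*)$, at its end $v\ge b_0$ within $R(c')$ of $x_0$. For large $n$
we thus obtain a lit point within $R(c')$ of $x$ at a prescribed large time before $t$. A last
application of $(*)$ proves the estimate. The final statement follows from $\|h\|_2^2\le8E_*$.
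\end{proof}

\noindent
From now on $R$ is a fixed large constant. A \emph{droplet} of a function $u$ is an interval of
length $2R$ on which $u\ge b$. For a solution $u$ on the circle $\T=\R/\ell\mathbb Z$, let $\sigma$
be the first time at which $u$ has a droplet. For $\eta>0$ let
$$
\sigma_\eta=\sigma\wedge\inf\big\{t:\ |\{s\le t:\|u(s)\|_\infty>\eta\}|\ge\Lambda^5\big\}.
$$

\begin{theorem}\label{rate}
Let $\Lambda^8\le\ell\le2\Lambda^8$. There is a rotation invariant probability measure $\pi$ on
$C(\T)$ with the following properties.
\begin{enumerate}[(a)]
\item $\|u\|_\infty\to0$ in $\pi$-probability, $\pi(u\ge\eps^{1/4})=e^{-o(1/\eps)}$, and
$\pi(\|u\|_\infty>M_1)=o(J)$ for a constant $M_1\ge1$ depending only on $a$.
\item Fix $\eta>0$. For the solution with initial law $\pi$,
$$
P(\sigma\le t)\sim P(\sigma_\eta\le t)\sim J\ell t
$$
uniformly in $\Lambda^3\le t\le2\tau$. The same holds with drift $f-\eps^2$.
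\end{enumerate}
\end{theorem}

\noindent
We defer the proof to Section \ref{sec3}.

\subsection{Main result in the stochastic case}

Call a continuous $v_0:\R\to[0,1]$ \emph{front-like} if $v_0(-\infty)=1$ and $v_0(x)=O(1/x)$ as
$x\to\infty$. The wave $v^{TW}$ is an example. Let $A_0(x)=x_+/c$ for front-like $v_0$, and
$A_0=\infty$ for $v_0=0$. For a Poisson process $\Pi$ of unit intensity on $\R_+\times\R$, the
arrival time in the Kolmogorov--Johnson--Mehl--Avrami model is
$$
A(x)=A_0(x)\wedge\min_{(s,y)\in\Pi}\Big(s+\frac{|x-y|}c\Big).
$$
Fix $\theta\in(b,1)$. We say that $x$ is \emph{excited} at time $t$ if $v(t)\ge\theta$ on
$[x-R,x+R]$, and denote the first such time by $A_\eps(x)$.

\begin{theorem}\label{main}
Let $v$ solve \eqref{SNag} on the whole line, with $v_0$ front-like or $v_0=0$, and let $T$ be given
by \eqref{J}. For every $\eps$ one can couple $v$ with $\Pi$ so that the following limits hold in
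probability.
\begin{enumerate}[(i)]
\item $T^{-1}A_\eps(Tx)-A(x)\to0$, locally uniformly in $x$.
\item $v(Tt,Tx)-1_{\{t>A(x)\}}\to0$ for all $t>0$ and $x\in\R$ with $t\ne A_0(x)$.
\item Let $v_0$ be front-like, and let $\zeta=\sup\{t:A(ct)=t\}$ be the time at which the front
meets a droplet. Then
$$
P(\zeta>t)=e^{-ct^2}.
$$
For every $\delta>0$, the set of $t\in[0,\zeta]$ at which $v(Tt)$ shows no $\delta$-wave within
distance $\delta T$ of $cTt$ has measure tending to $0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ell=\Lambda^8$ and $p=J\ell\tau$. We tile the half-plane by the cells
$$
Q_{ij}=[i\tau,(i+1)\tau)\times[j\ell,(j+1)\ell).
$$
It suffices to work in a window $[0,NT]\times[-NT,NT]$ with $N$ fixed. It contains $O(1/p)$ cells.
By \eqref{tame}, w.h.p. the noise is tame on every rectangle of $3\times3$ cells in the window.

\smallskip\noindent
\emph{Step 1: the Poisson process.}
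Glue the sides of a cell. Let $u^-$ be the solution on this cylinder with drift $f-\eps^2$ and an
independent initial datum of law $\pi$. In the coordinates of the cell, call it \emph{active} if
$\sigma_{a/6}>\Lambda^6$, $\sigma\le\tau$, and $u^-(\sigma)$ has a droplet inside
$[4\tau,\ell-4\tau]$. Cells are active independently. By Theorem \ref{rate} and rotation invariance,
each is active with probability $(1+o(1))p$. We can therefore couple $\Pi$, cell by cell, so that
w.h.p. the active cells in the window are exactly those containing a point of $T\Pi$.

Let $\tilde v$ be any solution of \eqref{SNag} in an active cell, and $d=u^--\tilde v$. By Lemma
\ref{compare}(b), $d\le\varrho$ on $[\tau,\ell-\tau]$ at time $\Lambda^6$. Where $d>0$ we have
$\partial_td\le\partial_x^2d+d-\eps^2$. Since $\varrho\le\eps^2$, it follows that afterwards
$$
d\le\varrho+M_0e^{2t}\big(e^{\tau-x}+e^{x+\tau-\ell}\big)\qquad\text{on }[\tau,\ell-\tau].
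$$
Consequently
\begin{equation}\label{seed}
\tilde v(\sigma)\ge b_0\quad\text{on the droplet of }u^-(\sigma).
\end{equation}

\smallskip\noindent
\emph{Step 2: droplets spread at least with speed $c$.}
Suppose $v(t_0)\ge b_0$ on $[x_0-R,x_0+R]$. By Lemma \ref{growth} there is
$t\in[t_0+\tau/2,t_0+\tau]$ at which all $x$ with $|x-x_0|\le(c-2\delta)(t-t_0)$ are excited. We
iterate along a line. Every $x$ is then excited at some time in each interval of length $2\tau$
after $t_0+|x-x_0|/(c-2\delta)$. By \eqref{seed} this applies to every active cell. For front-like
data it also applies with $t_0=0$ and any $x_0\le-C$. As $\delta$ is arbitrary,
$T^{-1}A_\eps(Tx)\le A(x)+o(1)$ locally uniformly in probability.

On a square of side $8\tau$ around a fixed point $(Tt,Tx)$ the noise is w.h.p. tame with $h=0$.
One more application of Lemma \ref{growth} gives (ii) on the event $t>A(x)$.

\smallskip\noindent
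\emph{Step 3: no other point is excited.}
Fix $c<c_1<c_2<c_3<1$ and a small $\eta\le a/6$, chosen below. For $i\ge1$ enlarge $Q_{ij}$ by
$\Lambda^6$ at both ends in time and by $3\tau$ on both sides. Let $u_{ij}$ be the solution of
\eqref{SNag} on the resulting cylinder, with an independent initial datum of law $\pi$. For $i=0$
start instead at time $0$, from $\pi$ conditioned on $u\ge\eps^{1/4}$. Call $Q_{ij}$ \emph{calm} if
the time $\sigma_\eta$ of $u_{ij}$ exceeds the height of its cylinder.

For $i\ge1$ a cell fails to be calm with probability $(1+o(1))p$. By \eqref{seed} for
$\tilde v=u_{ij}$ and Lemma \ref{growth}, it is both active and calm with probability $o(J)$. So it
is neither active nor calm with probability $o(p)$. In the row $i=0$ there are $O(J^{-1/2})$ cells,
and each fails to be calm with probability at most $Je^{o(1/\eps)}$. Hence w.h.p. every inactive
cell in the window is calm.

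Let $Q_{ij}$ be calm and $(i\tau,x)\in Q_{ij}$. We claim that
\begin{equation}\label{hyp}
v(i\tau)\le u_{ij}(i\tau)+2\varrho\quad\text{on }[x-c_3\tau,x+c_3\tau]
\end{equation}
implies
\begin{equation}\label{concl}
\begin{aligned}
v&\le u_{ij}+o(1)&&\text{on }[i\tau,(i+1)\tau]\times[x-R,x+R],\\
v&\le u_{ij}+\varrho&&\text{at }((i+1)\tau,x).
\end{aligned}
\end{equation}
Measure time from $i\tau$, and call $t$ quiet if $\|u_{ij}(t)\|_\infty\le\eta$. Define $X$ and $r$
by $X(0)=0$, $r(0)=2\varrho$ and
$$
(\dot X,\dot r)=(c_2,-\tfrac a2r)\ \text{ at quiet times},\qquad
(\dot X,\dot r)=(C_1,r)\ \text{ otherwise}.
$$
Then $X(\tau)\le c_2\tau+C_1\Lambda^5$, $\sup r=o(1)$ and $r(\tau)=o(\varrho)$. Take $\Psi$ from Lemma
\ref{spread}(b) with $\Psi(0)=M_0$. On $|y-x|\le c_3\tau-X(t)$ put
$$
\bar d=\Psi_++\Psi_-+r,\qquad \Psi_\pm=\Psi\big(c_3\tau-X(t)\pm(y-x)\big).
$$
Note that $\min(\Psi_+,\Psi_-)\le e^{-\kappa\tau}$ and
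$$
(\partial_t-\partial_y^2)\Psi_\pm\ge f(\Psi_\pm)+\kappa(\dot X-c_1)\Psi_\pm .
$$
At each point at most one summand of $\bar d$ is not $o(1)$. At quiet times we therefore have
$$
f(u_{ij}+\bar d)-f(u_{ij})\le f(\Psi_+)+f(\Psi_-)-ar+(C\eta+o(1))\,\bar d .
$$
At all times the left side is at most $\bar d$. So $\bar d$ is a supersolution of the equation for
$v-u_{ij}$ if $\eta$ is small and $C_1$ is large. It dominates $v-u_{ij}$ on the parabolic boundary,
by \eqref{hyp} and Lemma \ref{compare}(a). This proves \eqref{concl}.

By Lemma \ref{compare}(b), $u_{ij}\le u_{i+1,j'}+\varrho$ at $((i+1)\tau,x)$ whenever $x$ is within
$\tau$ of the column $j'$. Thus \eqref{concl} reproduces \eqref{hyp} in the next row. In the first
row \eqref{hyp} holds wherever $v_0\le\eps^{1/4}$, which for front-like data includes all points
beyond $C\eps^{-1/4}=o(T)$. By induction, \eqref{concl} holds whenever the backward cone of speed
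$c_3$ from $((i+1)\tau,x)$ meets only calm cells and $v_0\le\eps^{1/4}$ on its base.

In a calm cell $u_{ij}$ has no droplet, and $\theta>b$, so such points are not excited. Letting
$c_3\downarrow c$ completes (i). At a fixed point $(Tt,Tx)$ the corresponding $u_{ij}$ tends to $0$
in probability, uniformly on its cylinder, because w.h.p. it starts near $0$ and $h=0$. Lemma
\ref{compare}(b) then gives $v\ge u_{ij}-\varrho$. Together with \eqref{concl} this completes (ii).

\smallskip\noindent
\emph{Step 4: the shape of the wave.}
Up to a null set, $\zeta>t$ means that $\Pi$ has no point in the backward cone of speed $c$ from
$(t,ct)$. This cone has area $ct^2$, which gives the law of $\zeta$.

We may assume $\delta<1-\theta$. Bounded solutions of \eqref{Nag} on $\R\times\R$ take values in
$[0,1]$. So Proposition \ref{faster} for $\delta/2$ and compactness give $\beta$ and $C$ such that
for every large $n$ there are $n',\kappa$ with the following property. If $x$ is excited at time $t$
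and $h$ has norm at most $\kappa$ over $[t-n',t+n]$, then $x+cn+\beta m-C$ is excited at time $t+n$.
Here $m$ is the measure of the times in $[t,t+n]$ without a $\delta$-wave in $[x,x+Cn]$.

Starting from an initially excited site, move a marker by this rule. When the condition on $h$
fails, let the marker wait until the condition holds and its site is excited again. By Lemma
\ref{growth} and $\|h\|_2^2\le8E_*$, the total waiting time in an interval of length $\tau$ is
bounded. For $t=O(T)$ the position of the marker therefore satisfies
$$
x_t\ge ct+\beta m_t-(C/n+o(1))T ,
$$
where $m_t$ is the measure of the times before $t$ without a $\delta$-wave within $Cn$ of the marker.
On the other hand $A(x)=x/c$ on $[0,c\zeta]$. So (i) gives $x_t\le ct+o(T)$ until the marker reaches
$c\zeta T$, and this does not happen before time $\zeta T-o(T)$. Up to that time both $m_t$ and
$|x_t-ct|$ are at most $(C/n+o(1))T$. Since $n$ is arbitrary, (iii) follows.
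\end{proof}

\begin{remark}
For $t>\zeta$, part (ii) shows that $v$ is close to $1$ on both sides of $cTt$, so the wave has
disappeared. The probability that the signal, and not a spontaneous excitation, is the first to
arrive at distance $Tx$ tends to $e^{-x^2/c}$. For $v_0=0$ we obtain Avrami's law
$$
P\big(v(Tt,0)>\tfrac12\big)\to1-e^{-ct^2}.
$$
The theorem locates the front up to $o(T)$ and does not describe its finer fluctuations. The
prefactor in \eqref{J} relies on reversibility, and we make no claim about other types of noise.
\end{remark}

\section{Proof of Theorem \ref{rate}}\label{sec3}

\noindent
In this section all functions live on $\T$. We periodize $q$ and define $H$ accordingly. Then $F(q)$,
$\cE(q)-E_*$ and $q(0)-b$ are $O(e^{-\kappa\ell})$. This is smaller than any power of $\eps$, and we
suppress such errors. The two lowest eigenvalues of $H$ equal $-\lambda$ and $0$ up to the same
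error, and the others are at least $\kappa$. The normalized eigenfunctions $e_0>0$ and $e_1$ are even
and odd. With their derivatives they decay exponentially and converge to their counterparts on $\R$.
In particular $e_1\to q'/\sqrt{E_*}$.

Let $H_0=-\partial_x^2+a$ and $U(s)=V(s)-\frac a2s^2$. Let $\gamma_\eps$ be the centred Gaussian
measure with covariance $\eps H_0^{-1}$, let $\gamma=\gamma_1$, and put
$$
\mu(du)=\exp\Big(-\frac1\eps\int U(u)\,dx\Big)\gamma_\eps(du).
$$
We use two standard facts on the transition semigroup $P_t$ of \eqref{SNag} (see \cite{DP}). It is
symmetric in $L^2(\mu)$, with Dirichlet form $\eps\int\|\nabla G\|_2^2\,d\mu$, whose domain contains
the bounded $L^2$-Lipschitz functions. Since $f'\le\frac13$, the Bismut--Elworthy--Li formula gives
\begin{equation}\label{BEL}
\|\nabla P_tG\|_2\le C\big(\eps(t\wedge1)\big)^{-1/2}\|G\|_\infty ,
\end{equation}
with $C$ independent of $\ell$. We also note that a centred Gaussian field $\varphi$ with covariance
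at most $CH_0^{-1}$ satisfies $P(\|\varphi\|_\infty>s)\le C\ell e^{-\kappa s^2}$ and
$Ee^{\kappa\|\varphi\|_2^2}\le e^{C\ell}$. For small $\kappa$ it follows that
\begin{equation}\label{tail}
E\big[e^{\kappa\|\varphi\|_2^2};\ \|\varphi\|_\infty>\eps^{-1/10}\big]\to0 .
\end{equation}

Let $S_t$ be the flow of \eqref{Nag} on $\T$. Our reaction coordinate is
$$
\Theta(u)=\max_x\,(S_1u)(x).
$$
By \eqref{diff} it is Lipschitz in $L^2$ and in $L^\infty$, uniformly in $\ell$. Let $\cN_r$ be the
set of functions within uniform distance $r$ of a translate of $q$.

\begin{lemma}\label{landscape}
Let $g=g_\eps\in H^1(\T)$ satisfy $\Theta(g)\le b+C\eps^{1/4}$ and $\cE(g)\le2E_*$.
\begin{enumerate}[(a)]
\item $\|g\|_\infty+\|g'\|_2\le C$.
\item If $\limsup\cE(g)\le0$, then $\|g\|_\infty\to0$.
\item If $\Theta(g)\to b$ and $\limsup\cE(g)\le E_*$, then $g\in\cN_{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
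Let $g_1=S_1g$ and $D=\int_0^1\|F(S_tg)\|_2^2\,dt$. As $V(g_1)\ge-C\eps^{1/4}$,
\begin{equation}\label{split}
\cE(g)=D+\int\tfrac12g_1'^2+V_+(g_1)\,dx+o(1).
\end{equation}
Moreover $\|g-g_1\|_2^2\le D$. Since $e^{-t/3}\|F(S_tg)\|_2$ is nonincreasing,
$\|F(g_1)\|_2^2\le2D$.

Suppose that $g_1'^2+V_+(g_1)+F(g_1)^2$ has a small integral over a unit interval. Then $g_1$ is
close there to a constant $s\le b$ with $V(s)=f(s)=0$, that is, to $0$. Hence $|g_1|\le b/2$ outside
boundedly many unit intervals, $\|g_1\|_\infty\le C$, and $\min|g_1|\to0$. The set $\{g>b\}$ therefore
has bounded measure. So $\int V(g)\ge-C$ and $\|g'\|_2\le C$, and interpolation gives
$\|g-g_1\|_\infty\le CD^{1/4}$. This proves (a) and (b).

In (c), rotate a maximum point of $g_1$ to $0$. Consider the two arcs joining it to a point where
$g_1=o(1)$. By $\frac12g_1'^2+V_+\ge|g_1'|\sqrt{2V_+}$, each contributes at least $E_*/2-o(1)$ to
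\eqref{split}. Thus $D\to0$. Since $g_1(0)\to b$, $g_1'(0)=0$ and $F(g_1)\to0$ in $L^2$, we get
$g_1\to q$ in $C^1_{loc}$. Almost no energy is left outside a long interval, so $g_1$ is uniformly
small there.
\end{proof}

\begin{lemma}\label{LD}
Fix $K$. If every $g\in H^1(\T)$ within uniform distance $\eps^{1/4}$ of a point of the Borel set
$B$ has $\cE(g)\ge K$, then $\mu(B)\le e^{-(K-o(1))/\eps}$.
\end{lemma}

\begin{proof}
Let $I(u)=\min\{\frac12\la g,H_0g\ra:\|u-g\|_\infty\le\eps^{1/4}\}$. Borell's inequality gives
$\gamma_\eps(I>s)\le e^{-s/\eps}$. Since $\int U\ge-C\ell$, the set $I>\ell^2$ is negligible. For
$u\in B$ with $I(u)\le\ell^2$, the minimizer $g$ is bounded by $C\ell$, so
$$
\int U(u)=\int U(g)+o(1)\ge K-I(u)-o(1).
$$
Finally $\int_{I\le\ell^2}e^{I/\eps}d\gamma_\eps\le1+\ell^2/\eps$.
\end{proof}

\noindent
Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$.
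We define
$$
\chi=\chi_0\big((\Theta-b)/\sqrt\eps\big),\qquad \pi=\chi\mu/\mu(\chi),\qquad
\Sigma=\{|\Theta-b|\le\sqrt\eps\}.
$$
Call $u$ \emph{regular} if $\chi(u)>0$ and $\|u-g\|_\infty\le\eps^{1/4}$ for some $g$ with
$\cE(g)\le2E_*$. For fixed $r>0$ the two lemmas imply
\begin{equation}\label{static}
\begin{gathered}
\mu(\chi>0,\ \|u\|_\infty>r)\le e^{-\kappa/\eps},\qquad
\mu(\Sigma\setminus\cN_r)\le e^{-(E_*+\kappa)/\eps},\\
\mu(\chi>0,\ u\text{ not regular})=o(J).
\end{gathered}
\end{equation}
For small $r$, on $\|u\|_\infty\le r$ we have $\chi=1$ and $|\int U(u)|\le C\|u\|_\infty\|u\|_2^2$.
So \eqref{tail} gives $\mu(\chi)\to1$. Shifting the ball $\|u\|_\infty\le\eps^{1/4}$ by the constant
$2\eps^{1/4}$ and using the Cameron--Martin formula, we find
$\pi(u\ge\eps^{1/4})\ge\exp(-C\ell\eps^{-1/2})$. This proves part (a) of the theorem.

\medskip\noindent
We next study the neighbourhood of the nucleus. Let $\omega=e^{-H}\delta_0$. For small
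$\|\xi\|_\infty$,
\begin{equation}\label{Theta}
|\Theta(q+\xi)-b-\la\omega,\xi\ra|\le C\|\xi\|_\infty\|\xi\|_2 .
\end{equation}
Indeed, $d=S_1(q+\xi)-q$ satisfies $\|d\|_{C^1}\le C\min(\|\xi\|_\infty,\|\xi\|_2)$. The maximum of
$q$ is nondegenerate, so $\Theta(q+\xi)=b+d(0)+O(\|d'\|_\infty^2)$. Duhamel's formula bounds
$d(0)-\la\omega,\xi\ra$. Wherever $\nabla\Theta(u)$ exists, it is the kernel of the linearized flow
at a maximum point of $S_1u$. Hence $\|\nabla\Theta(u)-\omega\|_2\to0$ as $\|u-q\|_\infty\to0$. Put
$$
H_1=H+e_1\otimes e_1,\qquad \hat H=H_1+K\omega\otimes\omega,\qquad
H_*=H_1+2\lambda e_0\otimes e_0 .
$$

\begin{lemma}\label{det}
For $K$ and $\ell$ large, $\hat H\ge\kappa H_0$, and $\hat Z=\det(H_0^{-1}\hat H)^{-1/2}$ is bounded.
Moreover $Z_*=\det(H_0^{-1}H_*)^{-1/2}$ satisfies
\begin{equation}\label{Langer}
\frac\lambda{2\pi}\sqrt{\frac{E_*}{2\pi\eps}}\;Z_*\,e^{-E_*/\eps}\sim J .
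\end{equation}
\end{lemma}

\begin{proof}
We first argue on $\R$. Let $\varphi$ be orthogonal to $\omega$ and $e_1$, and let
$\psi=e^{-H}\varphi$, so that $\psi(0)=0$. Since $q'$ has no zero on either open half-line, the
ground state substitution gives $\la\psi,H\psi\ra\ge0$. Therefore
$$
\la\varphi,H\varphi\ra\ge\la\varphi,H(1-e^{-2H})\varphi\ra\ge\kappa\|\varphi\|_2^2 .
$$
As $\omega$ is even and lies in the domain of $H$, it follows that $\hat H\ge\kappa$ for large $K$.
A slowly varying partition of unity transfers this to large circles. Since $\hat H-H_0$ is bounded,
$\hat H\ge\kappa H_0$.

Consider the Fredholm determinant of $(H_0+z)^{-1}(H+z)$ for $z$ near $0$. The potential $H-H_0$
decays exponentially, and the Green's functions of $H_0+z$ converge boundedly as $\ell\to\infty$. By
Hadamard's inequality the Fredholm series converges locally uniformly to the determinant
$\mathsf d(z)$ on $\R$. The simple zero near $0$ comes from the eigenvalue of $e_1$, which is raised
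by $1$ in $H_*$. Hence $Z_*^{-2}\to|\mathsf d'(0)|$.

By the Jost--Pais formula (see \cite{Si}), $2\sqrt{a+z}\,\mathsf d(z)$ is the Wronskian of the
solutions of $(H+z)\psi=0$ with $\psi_\pm\sim e^{\mp\sqrt{a+z}\,x}$ at $\pm\infty$. At an eigenvalue
the $z$-derivative of this Wronskian is $\int\psi_+\psi_-$. For $z=0$ we have
$\psi_\pm=\mp\alpha q'/(6a^{3/2})$. Thus
$$
Z_*^{-2}\to\frac{\alpha^2E_*}{72\,a^{7/2}},
$$
which is \eqref{Langer}. Finally, $\hat H$ and $H_*$ are bounded below by $\kappa$ and differ by a
bounded operator of rank two, so $\hat Z\le CZ_*$.
\end{proof}

\noindent
Let $\cD$ be the set of functions having a droplet, and $\Phi$ the standard normal distribution
function.

\begin{lemma}\label{commit}
Uniformly in $\|\varphi\|_\infty\le\Lambda$ and $\Lambda^2\le t\le3\tau$,
$$
P_t1_{\cD}(q+\sqrt\eps\varphi)=\Phi\big(\sqrt\lambda\,\la e_0,\varphi\ra\big)+o(1).
$$
\end{lemma}

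\begin{proof}
Let $d\xi=-H\xi\,dt+\sqrt2\,dW$ with $\xi(0)=\varphi$, and let $t_*=\Lambda/10$. Splitting off the
mode $e_0$, we have w.h.p., uniformly on $[0,t_*]\times\T$,
$$
\xi(t)=e^{\lambda t}Y_te_0+O(\Lambda^C),\qquad
Y_t=\la e_0,\varphi\ra+\sqrt2\int_0^te^{-\lambda s}\,d\la e_0,W_s\ra .
$$
In particular $\|\xi\|_\infty\le\eps^{-1/20}$. The nonlinear term in the equation for
$(u-q)/\sqrt\eps$ is of order $\sqrt\eps\,\xi^2$, so Gronwall's lemma gives
$(u-q)/\sqrt\eps-\xi\to0$ up to time $t_*$. The variable $Y_{t_*}$ is normal with variance
$1/\lambda+o(1)$. Hence w.h.p.
$$
u(t_*)=q+se_0+o(|s|),\qquad \eps^{1/2-\lambda/20}\le|s|=o(1),
$$
and $s>0$ with probability $\Phi(\sqrt\lambda\la e_0,\varphi\ra)+o(1)$. The stochastic convolution
$z$ started at $t_*$ is w.h.p. $O(\sqrt\eps\Lambda^C)=o(|s|)$ up to time $3\tau$.

Let $\psi=e_0-\kappa_0$. Since $-f'(q)\ge a/2$ outside a bounded set, for small $\kappa_0>0$ we have
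$\psi(0)>0$ and
$$
-H\psi=\lambda e_0-\kappa_0f'(q)\ge\kappa .
$$
If $s<0$, then $q+s\psi$ is an upper barrier for $u-z$ up to time $3\tau$, and no droplet appears.
If $s>0$, then $q+s\psi$ is a lower barrier. It remains one if we let $s$ grow at a small
exponential rate up to a small constant $s_0$, which takes a time $O(\Lambda)$. The solution of
\eqref{Nag} on $\R$ starting from $q+s_0\psi$ increases to a bounded stationary solution that exceeds
$b$ at the origin, hence to $1$. By compactness $u$ has a droplet after a further bounded time. By
Lemma \ref{growth} with $h=0$, it has one at all times in $[\Lambda^2,3\tau]$.
\end{proof}

\begin{proposition}\label{flux}
For the solution with initial law $\pi$, $P(u(t)\in\cD)\sim J\ell t$ uniformly in
$\Lambda^3\le t\le3\tau$.
\end{proposition}

\begin{proof}
For $u\in\cD$, compare $S_tu$ with $S_tb$ on the droplet, using Lemma \ref{compare}(a) and the
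barrier $Ce^{2t-R}\cosh x$. This gives $\Theta(u)\ge S_1b-Ce^{-R}$. Since $S_1b>b$ and $R$ is large,
$\chi1_{\cD}=0$. Therefore
\begin{equation}\label{fluxformula}
\mu(\chi)\,P(u(t)\in\cD)=\int_0^t\!\int\Gamma_s\,d\mu\,ds,\qquad
\Gamma_s=-\eps\la\nabla\chi,\nabla P_s1_{\cD}\ra .
\end{equation}
The function $\Gamma_s$ is rotation invariant, and $|\Gamma_s|\le C(s\wedge1)^{-1/2}1_\Sigma$ by
\eqref{BEL}. By \eqref{static} we may restrict the integral to $\cN_r$, with $r$ small and fixed.

\emph{The translation mode.} Let $\|u-q\|_\infty\le r$ and $\xi(x)=\la u(\cdot+x),e_1\ra$. For a large
constant $C_1$, the set of $x$ with $\|u(\cdot+x)-q\|_\infty\le C_1r$ lies in an interval of length
$O(r)$. On that interval $\xi'=\sqrt{E_*}+O(r)+o(1)$, and the image of the set under $\xi$ contains
$[-r,r]$. So $(2\pi\eps)^{-1/2}\xi'e^{-\xi^2/2\eps}$ has integral $1-o(1)$ over the set. We insert
this integral and use rotation invariance:
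$$
\int_{\cN_r}\Gamma_s\,d\mu=\frac{\ell}{\sqrt{2\pi\eps}}
\int_{\cN_r\cap\{\|u-q\|_\infty\le C_1r\}}(1+o(1))\,\Gamma_s\,|\la u,e_1'\ra|\,
e^{-\la u,e_1\ra^2/2\eps}\,d\mu .
$$

\emph{Gaussian approximation.} Substitute $u=q+\sqrt\eps\varphi$. By the Cameron--Martin formula, the
measure $e^{-\la u,e_1\ra^2/2\eps}\mu(du)$ becomes
$$
\exp\Big(-\frac{E_*}\eps+O\big(\sqrt\eps\|\varphi\|_\infty\|\varphi\|_2^2\big)\Big)\nu(d\varphi),
\qquad \nu=e^{-\frac12\la\varphi,(H_1-H_0)\varphi\ra}\gamma .
$$
Let $\hat\gamma$ and $\gamma_*$ be the centred Gaussian measures with covariances $\hat H^{-1}$ and
$H_*^{-1}$, and let $y=\la e_0,\varphi\ra$. Then
\begin{equation}\label{nu}
\nu=\hat Ze^{K\la\omega,\varphi\ra^2/2}\,\hat\gamma=Z_*e^{\lambda y^2}\gamma_* .
\end{equation}
On $\Sigma$, \eqref{Theta} gives $\la\omega,\varphi\ra^2\le C+Cr^2\|\varphi\|_2^2$. By \eqref{tail} for
$\hat\gamma$, the region $\|\varphi\|_\infty>\eps^{-1/10}$ is negligible if $r$ is small. On its
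complement the error in the exponent tends to $0$, and so do $(\Theta-b)/\sqrt\eps-\la\omega,\varphi\ra$
and $\nabla\Theta-\omega$. Put $G_s(\varphi)=P_s1_{\cD}(q+\sqrt\eps\varphi)$. We obtain
$$
\int\Gamma_s\,d\mu=\ell\sqrt{\frac{E_*}{2\pi\eps}}\,e^{-E_*/\eps}
\Big(L(G_s)+o\big((s\wedge1)^{-1/2}\big)\Big),
$$
where
$$
L(G)=-\int\chi_0'(\la\omega,\varphi\ra)\,\la\omega,\nabla G\ra\,d\nu .
$$
By \eqref{BEL} and \eqref{nu}, $|L(G_s)|\le C(s\wedge1)^{-1/2}$. So the times $s\le\Lambda^2$
contribute $O(J\ell\Lambda^2)$ to \eqref{fluxformula}.

\emph{Evaluation.} Integration by parts in the direction $\omega$ gives
$$
L(G)=\int G\,\Big(\|\omega\|_2^2\,\chi_0''(\la\omega,\varphi\ra)
-\chi_0'(\la\omega,\varphi\ra)\la H_1\omega,\varphi\ra\Big)d\nu .
$$
Hence $|L(G)|\le C\|G\|_{L^2(\hat\gamma)}$. For $s\ge\Lambda^2$, Lemma \ref{commit} thus allows us to
replace $G_s$ by $\Phi(\sqrt\lambda y)$. Under $\gamma_*$ the variable $y$ is normal with variance
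$1/\lambda$ and independent of $y'=\la\omega,\varphi-ye_0\ra$, and $\la\omega,e_0\ra>0$. The factor
$e^{\lambda y^2}$ in \eqref{nu} cancels the two Gaussian densities:
$$
L\big(\Phi(\sqrt\lambda y)\big)
=-\frac{\lambda Z_*}{2\pi}\,E_{\gamma_*}\!\int_\R\la\omega,e_0\ra\,
\chi_0'\big(\la\omega,e_0\ra y+y'\big)\,dy=\frac{\lambda Z_*}{2\pi}.
$$
The assertion now follows from \eqref{Langer} and $\mu(\chi)\to1$.
\end{proof}

\noindent
It remains to exclude long excursions. Let $u^+\ge u$ be the solution with drift $f+\eps^2$ and the
same initial datum and noise as $u$. Let $\sigma^+$ be the first time at which it has a droplet.

\begin{lemma}\label{short}
Fix $\eta>0$ and let $\eps$ be small. If $u(0)$ is regular, the noise is tame on $[0,3\tau]\times\T$
and $\sigma_\eta\le2\tau$, then $\sigma^+\le\sigma_\eta$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $\eps\to0$, and put $t=\sigma_\eta$. Then neither $u^+$ nor
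$u$ has a droplet up to time $t$, and $\|u(s)\|_\infty>\eta$ on a subset of $[0,t]$ of measure
$\Lambda^5$. Let $g$ be as in the definition of regularity. Subtract $z$ and the heat flow of
$u(0)-g$ from $u$. This gives a function $w=u+O(\eps^{1/4})$ with
$$
\partial_sw=F(w)+\tilde h,\qquad w(0)=g,\qquad \|\tilde h\|_{L^2}\le C .
$$
By Lemma \ref{landscape}(a), $w$ is bounded and equicontinuous in $x$.

\emph{The dissipation is bounded.} We first show that
\begin{equation}\label{below}
\cE(w(s))\ge-C\|F(w(s))\|_2^2\qquad\text{for }s\le t .
\end{equation}
There are $n,\kappa$ such that $\int F(w)^2\ge\kappa$ over the $n$-neighbourhood of every unit interval
on which $w$ has negative energy. Otherwise we obtain in the limit a bounded stationary solution
that reaches a value at least $b$ and has nonpositive energy on a unit interval. It must be the
constant $1$, which contradicts the absence of droplets. Each unit interval has energy at least
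$-C$, so \eqref{below} follows.

The function $e(s)=\cE(w(s))+\frac12\int_s^t\|\tilde h\|_2^2$ satisfies
$$
e'\le-\tfrac12\|F(w)\|_2^2\le\kappa e,\qquad e(0)\le C,\qquad e\ge-C\ell .
$$
Once $e\le-1$, it decreases exponentially. Hence $e\ge-1$ up to time $t'=t-C\log\ell$, and
$$
\int_0^{t'}\|F(w)\|_2^2+\|\tilde h\|_2^2\,ds\le C .
$$

\emph{The solution freezes.} Divide $[0,t']$ into intervals of length $\Lambda^2$. At least
$\Lambda^3/2$ of them contain a time with $\|u\|_\infty>\eta$. On one of these, say $I_0$, the last
integral is $O(\Lambda^{-3})$. So $w$ varies on $I_0$ by $O(\Lambda^{-1/2})$ in $L^2$, and by $o(1)$
uniformly. Rotate a point with $|u|>\eta$ to the origin. Along a subsequence $u(s)$ converges to a
bounded stationary solution $\bar w$, locally uniformly in space and uniformly in $s\in I_0$. This
solution is neither $0$ nor $1$, so it is intermediate.

\emph{The perturbed solution escapes.} Take $\psi$ and $\kappa$ from Lemma \ref{unstable} for
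$\bar w$. The difference $d=u^+-u\ge0$ solves
$$
\partial_sd=\partial_x^2d+f(u+d)-f(u)+\eps^2 .
$$
On $I_0$, the function $r(s)\psi$ is a subsolution as long as $\dot r\le\kappa r+\eps^2$ and $r$ is at
most a small constant $r_0$. Starting from $r=0$ we reach $r_0$ in time $O(\Lambda)$. At the midpoint
of $I_0$ we therefore have $u^+\ge\bar w+r_0\psi-o(1)$ locally uniformly. By compactness and Lemma
\ref{unstable}, $u^+$ has a droplet a bounded time later. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Part (a) was proved after \eqref{static}. By Proposition \ref{flux},
$P(\sigma\le t)\ge(1-o(1))J\ell t$. Conversely, suppose that $\sigma\le t$, that $u(0)$ is regular
and that the noise is tame. By Lemma \ref{growth}, $u(s)\in\cD$ for all $s\in[t,t+\Lambda^2]$ outside
a set of bounded measure. With \eqref{tame} and \eqref{static} this gives
$$
(\Lambda^2-C)\big(P(\sigma\le t)-o(J)\big)\le\int_t^{t+\Lambda^2}P(u(s)\in\cD)\,ds .
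$$
Hence $P(\sigma\le t)\sim J\ell t$.

Adding $\pm\eps^2$ to the drift on $Q=[0,3\tau]\times\T$ is a Cameron--Martin shift of the noise,
with density
$$
\exp\big(\pm\eps^{3/2}W(Q)/\sqrt2-\eps^3|Q|/4\big).
$$
The density is $1+o(1)$ on the event $|W(Q)|\le1/\eps$. The complement of this event has probability
$o(J)$ before and after the shift. So the shift changes the probability of any event only by a
factor $1+o(1)$ and an additive term $o(J)$. By Lemma \ref{short},
$$
P(\sigma\le t)\le P(\sigma_\eta\le t)\le P(\sigma^+\le t)+o(J)=(1+o(1))J\ell t .
$$
The shift by $-\eps^2$ transfers both asymptotics to the drift $f-\eps^2$.
\end{proof}

\end{document}
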